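\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{propA}{Proposition A}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\spec}{spec}

\title[Conservative Camassa--Holm flow]{Factorization beyond the Hilbert--Schmidt group and the conservative Camassa--Holm flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We integrate the conservative Camassa--Holm flow by factorization, without sign or decay conditions. Every initial datum whose energy on $[x,x+1]$ is $o(x^2)$ has a unique global solution, given by an explicit formula; global existence fails for $O(x^2)$. We also prove that every solution of finite energy resolves into peakons in $H^1(\R)$.
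\end{abstract}

\maketitle

\section{Introduction}

The Camassa--Holm (CH) equation
\[
u_t-u_{xxt}+3uu_x=2u_xu_{xx}+uu_{xxx}
\]
is an integrable shallow water equation whose solitons are the peakons $ce^{-|x-ct|}$ \cite{CH}. Its smooth solutions can break. To continue them without loss of energy, one adjoins a measure $\mu\ge (u^2+u_x^2)\,dx$ and solves
\begin{equation}\label{CH}
u_t+uu_x+P_x=0,\qquad \mu_t+(u\mu)_x=(u^3-2Pu)_x,
\end{equation}
where
\[
P(x)=\frac14\int_\R e^{-|x-y|}\big(u(y)^2dy+d\mu(y)\big).
\]
Such conservative solutions were constructed for finite energy in \cite{BC}, \cite{HR}, and their uniqueness for $H^1$ data was proved in \cite{BCZ}. For data which are periodic or asymptotically constant, see \cite{GHR1}, \cite{GHR2}.

Li \cite{L1} solved the CH equation explicitly for Schwartz data with positive momentum $u_0-u_0''$. He showed that an isospectral kernel found by Camassa \cite{C} evolves by a Toda flow, and he integrated this flow by a factorization in the Hilbert--Schmidt group. The kernel contains the square root of the momentum, so breaking solutions are out of its reach. McKean \cite{M} had earlier integrated the equation by Fredholm determinants. The inverse spectral transform has since been developed for conservative solutions with exponentially decaying data \cite{E}. Its widest version known to us is that of Eckhardt and Kostenko \cite{EK}. They allow uniformly bounded local energy at one end of the line, but need exponential decay at the other, and they point out that their method does not allow nonzero asymptotics at both ends.

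Our first aim is to remove these restrictions. Suppose for simplicity that $\mu_0=(u_0^2+u_0'^2)\,dx$, and let $K_0$ be the operator with kernel
\begin{equation}\label{K0}
K_0(x,y)=\tfrac12e^{-|x-y|/2}\,(u_0-u_0')(\min(x,y)).
\end{equation}
We prove in Theorem \ref{main} that if $\mu_0([x,x+1])=o(x^2)$, then \eqref{CH} has a unique global solution, namely $u(q(\xi,t),t)=\partial_tq(\xi,t)$, where
\[
e^{q(\xi,t)}=\inf\Big\{(e^{tK_0}h,h):\ h\in L^2(\xi,\infty)\text{ of bounded support},\ \int e^{-x/2}h\,dx=1\Big\}.
\]
The formula remains valid through wave breaking. The growth condition is optimal, since linear data blow up. If the local energy is uniformly bounded, then $K_0$ is bounded, the flow is isospectral, and the solution is bounded uniformly in time.

Our second aim is the long time behaviour. McKean \cite{M} conjectured that decaying solutions split into a train of peakons. This is known for multipeakons \cite{BSS}, for certain infinite sums of peakons \cite{L2}, and, by Eckhardt and Teschl \cite{ET}, when the momentum is a finite measure. Asymptotic stability of peakons is known when that measure is nonnegative \cite{Mo}. In Theorem \ref{res} we prove the conjecture for \emph{all} data of finite energy, with convergence in the energy norm. In the uniformly local norm it holds as soon as the local energy tends to zero at infinity, and for no other bounded data. For finite energy the $j$th peakon is at $c_jt+o(|t|^{1/2})$, where $c_j$ is an eigenvalue of $K_0$, and this error term cannot be improved.

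Section 2 translates pairs $(u,\mu)$ into single-pair kernels. Section 3 treats the Toda flow of these kernels and derives the formula. The Cauchy problem is solved in Section 4, and the resolution into peakons is proved in Section 5. The Appendix shows that every conservative solution comes from the Toda flow.

Several ingredients are borrowed. The Toda flow on single-pair kernels and its factorization are those of \cite{L1}, applied to a different kernel. The eigenvalue problem for \eqref{K0} is a first order form of the spectral problem in \cite{E}, \cite{EK}. Criteria like Proposition \ref{classes} are known for canonical systems and strings \cite{RW}, \cite{EK}, and the use of the spectrum to bound the local energy comes from \cite{EK}. The variable $\sqrt{q_\xi}$ was used to pass through breaking in \cite{Le}. The Appendix selects characteristics by the method of \cite{BCZ}. For the Toda lattice, data growing like a power less than one are treated in \cite{KXZ}.

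\section{Single-pair kernels and the phase space}

A \emph{state} is a pair $(u,\mu)$, where $u\in H^1_{\rm loc}(\R)$ is real, $\mu=(u^2+u_x^2)\,dx+\nu$ with a Radon measure $\nu\ge0$, and $\mu([x,x+1])=O(x^2)$ as $|x|\to\infty$. We call the state \emph{sublinear}, \emph{bounded} or \emph{decaying} if $\mu([x,x+1])$ is $o(x^2)$, $O(1)$ or $o(1)$, respectively. It has \emph{finite energy} if $\mu(\R)<\infty$. Clearly
\begin{equation}\label{harnack}
|P_x|\le P,\qquad \mu([x-1,x+1])\le 4eP(x),
\end{equation}
and each of the growth conditions is equivalent to the same condition on $P$. Put
\[
v=u-u_x,\qquad \sigma=v^2dx+\nu=\mu-(u^2)_x\,dx,\qquad w(x)=\frac14\int_{-\infty}^xe^{y-x}d\sigma(y).
\]
An integration by parts gives
\begin{equation}\label{Pw}
P-P_x=2w+\tfrac12u^2\qquad\text{off the atoms of }\mu .
\end{equation}

Let $\cH=L^2(\R;\R^2)$, and let $\chi_\xi$ be multiplication by the indicator function of $(\xi,\infty)$. For $a,b\in L^2_{\rm loc}(\R;\R^2)$ we write
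\[
A(\xi)=\int_{-\infty}^\xi|a|^2,\qquad B(\xi)=\int_\xi^\infty|b|^2,\qquad W=AB,\qquad q=-\log B .
\]
The pair $(a,b)$ is \emph{admissible} if $A<\infty$, $0<B<\infty$, $B(-\infty)=\infty$ and $W\le C(1+q^2)$. Then $q$ is a nondecreasing, locally absolutely continuous map of $\R$ onto $\R$. With $\alpha=b/\sqrt B$ and $\beta=2\sqrt B\,a$ we have
\begin{equation}\label{W}
q'=|\alpha|^2,\qquad W(\xi)=\frac14\int_{-\infty}^\xi e^{q(\eta)-q(\xi)}|\beta(\eta)|^2d\eta .
\end{equation}
We say that $(a,b)$ \emph{represents} the state $(u,\mu)$ if
\begin{equation}\label{rep}
q_\#(\alpha\cdot\beta\,d\xi)=v\,dx,\qquad q_\#(|\beta|^2d\xi)=\sigma,
\end{equation}
where $q_\#$ denotes the push-forward of measures. In that case $W(\xi)=w(q(\xi))$ unless $q(\xi)$ is an atom of $\mu$. Let $\beta^\perp$ be the component of $\beta$ orthogonal to $\alpha$, with $\beta^\perp=\beta$ where $\alpha=0$.

\begin{proposition}\label{dictionary}
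Every admissible pair represents exactly one state, and for this state
\begin{equation}\label{nu}
\beta=v(q)\alpha+\beta^\perp,\qquad \nu=q_\#(|\beta^\perp|^2d\xi).
\end{equation}
Every state is represented by an admissible pair.
\end{proposition}

\begin{proof}
The function $q$ is injective off its intervals of constancy, and $\alpha=0$ a.e.\ on these. Hence \eqref{nu} defines a function $v$ and a measure $\nu$. Since $q_\#(|\alpha|^2d\xi)=dx$, they satisfy \eqref{rep}. By \eqref{W}, the bound on $W$ is equivalent to $\sigma([x,x+1])=O(x^2)$. The only solution of $u-u_x=v$ of polynomial growth is
\begin{equation}\label{uv}
u(x)=\int_x^\infty e^{x-y}v(y)\,dy=O(|x|),
\end{equation}
and this gives the state.

Conversely, given a state, let $q$ be the continuous nondecreasing inverse of a distribution function of $dx+\nu$. Then $0\le q'\le 1$ and $q_\#((1-q')\,d\xi)=\nu$. Take
\[
a=\tfrac12e^{q/2}\big(v(q)\sqrt{q'},\sqrt{1-q'}\big),\qquad b=e^{-q/2}\big(\sqrt{q'},0\big).\qedhere
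\]
\end{proof}

To an admissible pair we attach the symmetric operator $K=K_-+K_+$, where
\[
(K_-\varphi)(\xi)=b(\xi)\int_{-\infty}^\xi a\cdot\varphi,\qquad
(K_+\varphi)(\xi)=a(\xi)\int_\xi^\infty b\cdot\varphi .
\]
Its kernel is $K(\xi,\eta)=a(\xi)b(\eta)^T$ for $\xi<\eta$. If $\nu=0$, the construction above with $q(\xi)=\xi$ gives a scalar pair, and the kernel is \eqref{K0}.

\begin{lemma}\label{schur}
Let $N>0$ satisfy $N(x)\le(1+|x-y|)N(y)$, and suppose that $W\le\ve^2N(q)^2$. Then the kernel $e^{|q(\xi)-q(\eta)|/3}|K(\xi,\eta)|/N(q(\eta))$ defines an operator on $L^2(\R)$ of norm at most $C\ve$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $I_n=q^{-1}[n,n+1)$. For $n\le m$, the $L^2$ norm of $K$ on $I_n\times I_m$ or on $I_m\times I_n$ is at most
\[
\sqrt2\,\|a\|_{L^2(I_n)}\|b\|_{L^2(I_m)}\le\sqrt2\,\ve N(n+1)e^{(n+1-m)/2}.
\]
So the blocks of the operator in question have norms at most $C\ve(1+|m-n|)e^{-|m-n|/6}$. This is summable in $m-n$.
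\end{proof}

We use the lemma with $N=1$ and with $N_R(x)=(R^2+x^2)^{1/2}$, $R\ge1$. In the second case, write $N$ also for multiplication by $N_R(q)$, and put $\widetilde N=N/(1+\tau N)$ with $\tau>0$. Since $N_R$ is $1$-Lipschitz, the lemma gives an absolute constant $C_0$ such that, for $T\in\{K_-,K_+,K\}$ and $0\le\lambda\le\frac14$,
\begin{equation}\label{weights}
\|e^{\lambda N}Te^{-\lambda N}N^{-1}\|,\quad
\|N^{-1/2}e^{\lambda N}Te^{-\lambda N}N^{-1/2}\|,\quad
\|\widetilde NT\widetilde N^{-1}-T\|\ \le\ C_0\ve .
\end{equation}
It also gives $\|N^mTN^{-m-1}\|\le C_m\ve$. Thus $K_\pm$ and $K$ act on the space $\cS$ of those $\varphi$ with $N^m\varphi\in\cH$ for all $m$.

The state can be read off from the unit vectors
\[
k_x=e^{x/2}1_{\{q>x\}}\,b\in\cS,\qquad (k_x,k_y)=e^{-|x-y|/2}.
\]

\begin{lemma}\label{ident}
If $x=q(\xi)$, then
\begin{equation}\label{moments}
(Kk_x,k_x)=u(x),\qquad \|Kk_x\|^2=P(x)+\tfrac12u(x)^2,\qquad \|(1-\chi_\xi)Kk_x\|^2=W(\xi).
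\end{equation}
In particular, $W(\xi)+\frac12u(x)^2\le P(x)$.
\end{lemma}

\begin{proof}
We have $k_x=B(\xi)^{-1/2}\chi_\xi b$, so $Kk_x=\sqrt{B(\xi)}\,a$ on $(-\infty,\xi)$. This is the third identity. By \eqref{rep} and \eqref{uv},
\[
(Kk_x,k_x)=2(K_+k_x,k_x)=\int_\xi^\infty e^{x-q}\,\alpha\cdot\beta=u(x).
\]
On $(\xi,\infty)$ we have $Kk_x=\frac12e^{(x-q)/2}(V(q)\alpha+\beta)$, where $V(y)=\int_x^yv$. Hence
\[
\|Kk_x\|^2=\frac14\int_\R e^{-|x-y|}d\sigma(y)+\frac14\int_x^\infty e^{x-y}(V^2+2Vv)\,dy .
\]
Integrating by parts, with $e^{-y}v=-(e^{-y}u)_y$, we find that the last term equals
\[
\int_x^\infty e^{x-y}Vv\,dy=\int_x^\infty e^{x-y}uv\,dy=\frac12u(x)^2+\frac12\int_x^\infty e^{x-y}u^2dy .
\]
The second identity follows on inserting $\sigma=\mu-(u^2)_y\,dy$. The final assertion holds because $\|\chi_\xi Kk_x\|\ge|u(x)|$.
\end{proof}

In view of this lemma, \eqref{weights} holds with $\ve$ equal to
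\[
\ve_R=\sup_x\sqrt{P(x)}/N_R(x),
\]
and $|u|\le\sqrt2\,\ve_RN_R$. A state is sublinear exactly when $\ve_R\to0$ as $R\to\infty$.

\begin{proposition}\label{classes}
{\rm(a)} $K$ is bounded if and only if the state is bounded, and $\sup P\le\|K\|^2\le C\sup W\le C\sup P$.

{\rm(b)} $K$ is compact if and only if the state is decaying.

{\rm(c)} The Hilbert--Schmidt norm satisfies $2\|K\|_2^2=\mu(\R)$.
\end{proposition}

\begin{proof}
Part (a) follows from Lemmas \ref{schur} and \ref{ident}. If $K$ is compact, then $P\to0$, because $k_x\to0$ weakly as $|x|\to\infty$. Conversely, replacing $a$ by $1_{(-n,n)}a$ gives a Hilbert--Schmidt operator. By (a), the square of its distance from $K$ is at most $C\sup_{|\xi|\ge n}W$, which tends to zero for a decaying state. Finally, $2\|K\|_2^2=4\int|a|^2B=\sigma(\R)$. By \eqref{uv}, $v\in L^2$ if and only if $u\in H^1$, and then $\|v\|_{L^2}=\|u\|_{H^1}$. So $\sigma(\R)=\mu(\R)$.
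\end{proof}

\section{The Toda flow and its factorization}

A \emph{conservative solution} on an interval $J\ni0$ is a family of states $(u(t),\mu(t))$ such that $u$ is continuous on $\R\times J$, $\mu(t)$ is vaguely continuous, $P\le C(1+x^2)$ locally uniformly in $t$, and \eqref{CH} holds in distributions. A \emph{lift} of the solution is a measurable family of admissible pairs which represent these states and satisfy $\dot q=u(q,t)$ for every $\xi$, and
\begin{equation}\label{ode}
\dot a=Ab,\qquad \dot b=-Ba
\end{equation}
for almost every $\xi$, in integrated form. By Proposition A in the Appendix, every conservative solution has a lift, which may start from any pair representing the initial state.

For $\xi<\eta$, the kernels of $K_-K_+$ and $K_+K_-$ are $A(\xi)b(\xi)b(\eta)^T$ and $B(\eta)a(\xi)a(\eta)^T$. Hence \eqref{ode} implies the following identity between kernels:
\begin{equation}\label{lax}
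\dot K=[K_-,K_+]=[K_-,K]=\tfrac12[K,K_+-K_-].
\end{equation}
This is the Toda flow of \cite[Theorem 3.2]{L1}. We solve it first for bounded states.

\begin{theorem}\label{bounded}
Let $(a_0,b_0)$ represent a bounded state. Then there is a conservative solution on $\R$ with a lift starting from $(a_0,b_0)$, such that
\begin{equation}\label{fact}
e^{-tK_0/2}=g_-(t)g_+(t)^{-1},\qquad K(t)=g_\pm(t)^{-1}K_0\,g_\pm(t).
\end{equation}
Here $g_+(t)$ is orthogonal, while $g_-(t)$ and its inverse are bounded and preserve each space $\chi_\xi\cH$.
\end{theorem}

\begin{proof}
Put $\rho^2=|\alpha_0|^2+|\beta_0|^2$. Let $E$ be the Banach space of pairs with $|a|\le M\rho e^{q_0/2}$ and $|b|\le M\rho e^{-q_0/2}$ a.e., the norm being the least such $M$. The measure $(q_0)_\#(\rho^2d\xi)=dx+\sigma_0$ has uniformly bounded mass on unit intervals. Hence $A\le CM^2e^{q_0}$ and $B\le CM^2e^{-q_0}$, and the Schur test with the function $\rho$ gives $\|K_\pm\|\le CM^2$. So the right side of \eqref{ode} is a continuous cubic polynomial on $E$. There is a local solution, along which $K_\pm$ are $C^1$ in norm and \eqref{lax} holds.

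Define $g_\pm$ by $g_\pm(0)=I$ and
\begin{equation}\label{g}
\dot g_-=-g_-K_-,\qquad \dot g_+=\tfrac12g_+(K_+-K_-).
\end{equation}
Since $K_-$ preserves $\chi_\xi\cH$ and $K_+-K_-$ is skew, $g_\pm$ have the stated form. By \eqref{lax}, $g_\pm Kg_\pm^{-1}$ are constant. The derivative of $g_-g_+^{-1}$ is $-\frac12g_-Kg_+^{-1}=-\frac12K_0g_-g_+^{-1}$. This proves \eqref{fact}, and in particular $\|K(t)\|=\|K_0\|$. Now
\begin{equation}\label{AB}
\sqrt{AB}=\|(1-\chi_\xi)K\chi_\xi\|\le\|K_0\|,\qquad
\dot B=-2\int_\xi^\infty B\,a\cdot b=-(K\chi_\xi b,\chi_\xi b).
\end{equation}
Therefore $|\dot B|\le\|K_0\|B$. It follows that $Be^{q_0}$, its reciprocal and $Ae^{-q_0}$ are at most $Ce^{\|K_0\||t|}$. By \eqref{ode} and Gronwall's inequality, the norm in $E$ cannot blow up. The solution is thus global and consists of admissible pairs.

It remains to check that the corresponding states form a conservative solution. Put $U=u(q,t)$. By \eqref{AB} and \eqref{moments}, $\dot q=U$. Both $q$ and $U=-\dot B/B$ are jointly continuous, and $|q-q_0|\le\|K_0\||t|$, so $u$ is continuous. By \eqref{rep}, $\sigma(t)$ and hence $\mu(t)$ are vaguely continuous. Using $U_\xi=U|\alpha|^2-\alpha\cdot\beta$, we obtain from \eqref{ode}
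\[
\partial_t(\alpha\cdot\beta)=-2W_\xi,\qquad \partial_t|\beta|^2=4W\alpha\cdot\beta-U|\beta|^2=-4(UW)_\xi .
\]
Differentiate $\int\varphi(q)\,\alpha\cdot\beta\,d\xi$ and $\int\varphi(q)|\beta|^2d\xi$ in $t$, for $\varphi\in C_c^\infty(\R)$. As $Wq_\xi=w(q)q_\xi$ a.e., the result is
\[
v_t+(uv+2w)_x=0,\qquad \sigma_t+(u\sigma+4uw)_x=0 .
\]
By \eqref{Pw}, the first equation says that $(1-\partial_x)(u_t+uu_x+P_x)=0$. Since $1-\partial_x$ is injective on tempered distributions, the first equation of \eqref{CH} follows. In particular $u_t\in L^2_{\rm loc}$ and $(u^2)_t+u(u^2)_x=-2uP_x$. Hence, by \eqref{Pw} again,
\[
\mu_t+(u\mu)_x=-(4uw+2uP_x)_x=(u^3-2Pu)_x .\qedhere
\]
\end{proof}

To go beyond bounded states we need an estimate which does not involve $\|K_0\|$.

\begin{proposition}\label{apriori}
There is an absolute constant $C_1$ such that the solutions of Theorem \ref{bounded} satisfy, for all $R\ge1$,
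\[
\ve_R(t)\le2C_1\ve_R(0)\qquad\text{whenever}\quad 2C_1^2\ve_R(0)|t|\le1 .
\]
\end{proposition}

\begin{proof}
Fix $x$ and $t$, and let $\psi(s)=g_+(s)^{-1}g_+(t)k_x(t)$. Then $\dot\psi=\frac12(K_--K_+)\psi$. Write $N(s)=N_R(q(\cdot,s))$. By \eqref{moments}, \eqref{fact} and \eqref{weights},
\[
\sqrt{P(x,t)}\le\|K(t)k_x(t)\|=\|K_0\psi(0)\|\le C_0\ve_R(0)\|N(0)\psi(0)\|.
\]
We have $|\partial_s\log\widetilde N|\le|U|/N\le\sqrt2\,\ve_R(s)$. As $K_--K_+$ is skew, the third bound in \eqref{weights} gives
\[
\big|\partial_s\log\|\widetilde N(s)\psi(s)\|\big|\le(\sqrt2+C_0)\ve_R(s).
\]
Integrate, let $\tau\to0$, and use $\|N(t)k_x(t)\|^2=\int_0^\infty N_R(x+y)^2e^{-y}dy\le5N_R(x)^2$. For a suitable $C_1$ we get
\[
\ve_R(t)\le C_1\ve_R(0)Y(t),\qquad Y(t)=\exp\Big(C_1\Big|\int_0^t\ve_R(s)\,ds\Big|\Big).
\]
Thus $|\dot Y|\le C_1^2\ve_R(0)Y^2$, so $1/Y(t)\ge1-C_1^2\ve_R(0)|t|$.
\end{proof}

We come to the formula. The vector $\psi(t)$ in its proof is $g_-(t)^{-1}h$, which makes sense even when $K_0$ is unbounded. Put
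\[
Q_t(h)=\sum_{n=0}^\infty\frac{t^n}{n!}(K_0^nh,h).
\]
This series is what we mean by $(e^{tK_0}h,h)$ in the unbounded case.

\begin{theorem}\label{formula}
Consider any lift of any conservative solution. Suppose that $\ve_R(s)\le\ve$ for $s$ between $0$ and $t$, and that $20(C_0+1)\ve|t|\le1$. Then $Q_t(h)$ converges for all $h\in\cH$ of bounded support, and for every $\xi$
\begin{equation}\label{q}
e^{q(\xi,t)}=\inf\Big\{Q_t(h):\ h\in\chi_\xi\cH\text{ of bounded support},\ \int h\cdot b_0=1\Big\}.
\end{equation}
\end{theorem}

\begin{proof}
All times lie between $0$ and $t$. Put $\|\varphi\|_{\lambda,s}=\|e^{\lambda N(s)}\varphi\|$. As in Ovsyannikov's method, we pay for the growth of $K$ by lowering $\lambda$. Apply the first bound in \eqref{weights} $n$ times, each time with $N\le\frac n{e\lambda}e^{\lambda N/n}$. Since $(n/e)^n\le n!$, this gives
\begin{equation}\label{analytic}
\|K(s)^n\varphi\|\le n!\,(C_0\ve/\lambda)^n\|\varphi\|_{\lambda,s},\qquad 0<\lambda\le\tfrac14 .
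\end{equation}

Consider the equation $\dot\psi=K_-\psi$ for functions supported in $[\xi,\infty)$. As $K_-$ is lower triangular, this is a closed equation with bounded coefficients on each $L^2(\xi,\xi')$. So it is uniquely solvable in $L^2_{\rm loc}$, starting from any time $s_0$. Let $\frac1{20}\le\lambda_0\le\frac14$ and $\lambda(s)=\lambda_0-(C_0+1)\ve|s-s_0|$. We have $\lambda|\partial_sN|\le\ve N$. Together with the second bound in \eqref{weights}, this shows that the norm of $e^{\lambda(s)N(s)}\psi(s)$ in $L^2(\xi,\xi')$ does not increase as $s$ moves away from $s_0$. Letting $\xi'\to\infty$, we get
\begin{equation}\label{loss}
\|\psi(s)\|_{\lambda_0-1/20,\,s}\le\|\psi(s_0)\|_{\lambda_0,s_0}.
\end{equation}

Now let $\psi(0)=h\in\chi_\xi\cH$ with $\|h\|_{1/5,0}<\infty$. The space $\cS$ does not depend on $s$, since $|\partial_s\log N|\le\sqrt2\,\ve$. The vectors $\psi(s)$ and $\chi_\xi b(s)$ are bounded in $\cS$. By Lemma \ref{schur}, the bounds for $K_\pm$ on $\cS$ are uniform in $s$ and hold for the absolute values of the kernels. Fubini's theorem therefore justifies the product rule, in integrated form, in the next two computations.

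First, $\partial_s(\chi_\xi b)=-\chi_\xi K_+\chi_\xi b$ and $K_+=K_-^*$. Hence
\begin{equation}\label{pairing}
(\psi(t),\chi_\xi b(t))=(h,\chi_\xi b_0).
\end{equation}
Second, \eqref{lax} gives $\partial_s(K^n\psi)=K_-K^n\psi$. So the moments $M_n=(K^n\psi,\psi)$ satisfy
\[
\dot M_n=(K_-K^n\psi,\psi)+(K^n\psi,K_-\psi)=M_{n+1}.
\]
By \eqref{analytic} with $\lambda=\frac3{20}$ and \eqref{loss}, $|t|^n|M_n(s)|/n!\le3^{-n}\|h\|_{1/5,0}^2$. Taylor's formula now yields
\begin{equation}\label{norm}
\|\psi(t)\|^2=Q_t(h).
\end{equation}
The same estimate shows that the quadratic form $Q_t$ is continuous in $\|\cdot\|_{1/5,0}$.

By \eqref{pairing}, \eqref{norm} and the Cauchy--Schwarz inequality, $(h,\chi_\xi b_0)^2\le B(\xi,t)Q_t(h)$. To see that the constant $B(\xi,t)=e^{-q(\xi,t)}$ is best possible, solve backwards from $\psi(t)=1_{(\xi,\xi')}b(t)$. By \eqref{loss} with $\lambda_0=\frac14$, the vector $h=\psi(0)$ has $\|h\|_{1/5,0}<\infty$. For large $\xi'$ it satisfies
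\[
(h,\chi_\xi b_0)^2/Q_t(h)=B(\xi,t)-B(\xi',t).
\]
Approximate $h$ by its truncations, and let $\xi'\to\infty$.
\end{proof}

\section{The Cauchy problem for the Camassa--Holm equation}

\begin{theorem}\label{main}
Let $(u_0,\mu_0)$ be a state, represented by $(a_0,b_0)$.

{\rm(a)} There is a conservative solution with this initial value on some interval around $0$. Any two such solutions agree on their common interval.

{\rm(b)} If $\mu_0([x,x+1])=o(x^2)$, then the solution is global and remains sublinear. For all $\xi$ and $t$ it satisfies
\[
u(q(\xi,t),t)=\partial_tq(\xi,t),
\]
where $q$ is given by \eqref{q}, and $q(\cdot,t)$ maps $\R$ onto $\R$.

{\rm(c)} If the state is bounded, then \eqref{fact} holds, and
\begin{equation}\label{qb}
q(\xi,t)=-\log\big((\chi_\xi e^{tK_0}\chi_\xi)^{-1}\chi_\xi b_0,\ \chi_\xi b_0\big),
\end{equation}
the inverse being taken in $\chi_\xi\cH$. Moreover, for all $x$ and $t$,
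\[
\min\spec K_0\le u\le\max\spec K_0,\qquad P+\tfrac12u^2\le\|K_0\|^2 .
\]

{\rm(d)} For every $T>0$, the solution with $u_0=-x/(3T)$ and $\nu_0=0$ blows up at time $T$. So $o(x^2)$ cannot be replaced in {\rm(b)} by $O(x^2)$, however small the constant.
\end{theorem}

\begin{proof}
\emph{Existence.} Let $\zeta\in C_c^\infty(\R;[0,1])$ equal $1$ near $0$. The states with $u_0^n=\zeta(x/n)u_0$ and $\nu_0^n=\zeta(x/n)\nu_0$ are bounded, and $P_0^n\le CP_0$. By Proposition \ref{apriori}, the corresponding solutions satisfy
\begin{equation}\label{unif}
\ve_R^n(t)\le C\ve_R(0)\qquad\text{for }C\ve_R(0)|t|\le1,
\end{equation}
with $C$ independent of $n$ and $R$. On such a time interval, $u^n(t)$ is bounded in $H^1_{\rm loc}$ and $\mu^n(t)$ is locally bounded. By \eqref{CH}, $u_t^n$ is bounded in $L^2_{\rm loc}$ uniformly in $t$, and $\int\varphi\,d\mu^n(t)$ is uniformly Lipschitz in $t$ for each $\varphi\in C_c^\infty$. Along a subsequence, therefore, $u^n\to u$ locally uniformly and $\mu^n(t)\to\mu(t)$ vaguely for every $t$, with $\mu$ vaguely continuous. By \eqref{unif}, $P^n\to P$ pointwise and locally boundedly. So \eqref{CH} and \eqref{unif} pass to the limit, and $\mu\ge(u^2+u_x^2)\,dx$ by lower semicontinuity. This gives a local solution. For a sublinear state, $\ve_R(0)\to0$ as $R\to\infty$, and a diagonal argument gives a global solution.

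\emph{Uniqueness.} Let $(u,\mu)$ and $(\tilde u,\tilde\mu)$ be two solutions. By Proposition A, both have lifts starting from $(a_0,b_0)$. By Theorem \ref{formula} with $R=1$, these lifts have the same $q$ for small $|t|$, so $u=\tilde u$ there. The first equation of \eqref{CH} then shows that $P-\tilde P=\kappa(t)$ does not depend on $x$, and thus $\mu-\tilde\mu=2\kappa\,dx$. The second gives $\dot\kappa=-2\kappa u_x$. Test this against a function of $x$ with integral one. Since $\kappa(0)=0$, we get $\kappa=0$. The argument can be restarted at any time at which the solutions agree, and the set of such times is closed. This proves (a).

For (b), fix $t$. By \eqref{unif}, $\sup_{|s|\le|t|}\ve_R(s)\to0$ as $R\to\infty$. So the state at time $t$ is sublinear, and Theorem \ref{formula} applies for large $R$.

In (c), the solution is that of Theorem \ref{bounded}. On $\chi_\xi\cH$, $Q_t$ is the form of the positive invertible operator $\chi_\xi e^{tK_0}\chi_\xi$, so \eqref{q} reduces to \eqref{qb}. The bounds follow from \eqref{moments} and \eqref{fact}.

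For (d), let $u=\gamma(t)x$ and $\mu=\gamma^2(x^2+1)\,dx$. Then $P=\gamma^2(x^2+\frac52)$, and both equations \eqref{CH} hold if $\dot\gamma=-3\gamma^2$. Take $\gamma=1/(3(t-T))$ and use (a).
\end{proof}

\begin{remark}\label{rem}
(a) If $\nu_0=0$, then $\nu(t)=0$ for almost every $t$, so $u$ is a weak solution of the CH equation itself. Indeed, we may take $a$ and $b$ scalar. By \eqref{ode}, a zero of $b(\xi,\cdot)$ at which $a\ne0$ is isolated. The claim follows from \eqref{nu} and Fubini's theorem.

(b) The substitution $u(x,t)\mapsto u(x-\kappa t,t)+\kappa$ removes a linear dispersion term $2\kappa u_x$ and preserves the sublinear and bounded classes. So the theorem also solves the dispersive CH equation.

(c) Let $u_0\in H^1(\R)$, $\nu_0=0$, and suppose that $m_0=u_0-u_0''$ is a nonnegative measure. Then \eqref{K0} can be written as $K_0=\frac12\int k_x\otimes k_x\,dm_0(x)\ge0$. Thus $K_0=SS^*$, where $S:L^2(m_0)\to\cH$ is given by $S\varphi=2^{-1/2}\int\varphi(x)k_x\,dm_0(x)$. The operator used in \cite{L1} is unitarily equivalent to $S^*S$. For a single peakon, $K_0=c\,k_0\otimes k_0$, and \eqref{qb} gives $e^{\pm q}=e^{\pm\xi}+e^{\pm ct}-1$ for $\pm\xi\ge0$.
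\end{remark}

\section{Resolution into peakons}

In this section the initial state is decaying, so that $K_0$ is compact. Let $c_1,c_2,\dots$ be its nonzero eigenvalues, in order of nonincreasing modulus. If there are only finitely many, then $n$ below does not exceed their number, and the remaining $c_j$ are read as zero.

\begin{theorem}\label{res}
The nonzero eigenvalues of $K_0$ are simple. There are functions $x_j(t)$, with $x_j(t)/t\to c_j$ as $t\to\pm\infty$, for which the remainders
\[
u^{(n)}=u-\sum_{j\le n}c_je^{-|x-x_j(t)|},\qquad \mu^{(n)}(t)=\big((u^{(n)})^2+(u^{(n)}_x)^2\big)dx+\nu(t)
\]
have the following properties for every $n$.

{\rm(a)} $\displaystyle\limsup_{t\to\pm\infty}\ \sup_x\ \mu^{(n)}(t)([x-1,x+1])\le4e\,c_{n+1}^2$.

{\rm(b)} If the energy is finite, then $2\sum c_j^2=\mu_0(\R)$, $x_j(t)=c_jt+o(|t|^{1/2})$, and
\[
\lim_{t\to\pm\infty}\nu(t)(\R)=0,\qquad \lim_{t\to\pm\infty}\|u^{(n)}(t)\|_{H^1(\R)}^2=2\sum_{j>n}c_j^2 .
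\]
\end{theorem}

We shall show that each eigenvector of $K(t)$ stays localized and travels at a speed equal to its eigenvalue. Different eigenvectors then separate, and this forces each of them to approach a vector $\pm k_x$.

We use the lift of Theorem \ref{bounded}. Constants may depend on the initial state and on the eigenvalue, but not on $t$ or $\xi$. Put
\[
\delta(x,t)=\|K(t)k_x(t)\|\le\|K_0\|,\qquad \Omega(r)=\sup_{t,x}\int_x^{x+r}\delta(z,t)\,dz .
\]
The function $\Omega$ is nondecreasing and subadditive. By Lemma \ref{ident}, $P\le\delta^2\le2P$. So \eqref{harnack} gives
\begin{equation}\label{slow}
\delta(x,t)\le\sqrt2\,e^{|x-z|/2}\delta(z,t),\qquad \mu(t)([x-1,x+1])\le4e\,\delta(x,t)^2 .
\end{equation}

Let $c\ne0$ be an eigenvalue, and let $\phi(t)=g_+(t)^{-1}\phi(0)$ be a corresponding unit eigenvector of $K(t)$. Abbreviate $\chi=\chi_\xi$ and $k=k_{q(\xi,t)}$, and define
\[
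\theta=\|\chi\phi\|^2,\qquad f=(\phi,k)=B^{-1/2}\int_\xi^\infty b\cdot\phi,\qquad p=B^{1/2}\int_{-\infty}^\xi a\cdot\phi .
\]
Then $f^2\le\theta$, $p^2\le W(1-\theta)$, and
\begin{equation}\label{sys}
c\phi=p\alpha+\tfrac12f\beta,\qquad f_\xi=\tfrac12|\alpha|^2f-\alpha\cdot\phi,\qquad p_\xi=-\tfrac12|\alpha|^2p+\tfrac12\beta\cdot\phi .
\end{equation}
This is a trace-free linear system for $(f,p)$, with coefficients bounded by $C(|\alpha|^2+|\beta|^2)$. In particular $(f,p)$ never vanishes. For two eigenvectors with the same eigenvalue, the Wronskian is constant and tends to zero as $\xi\to\infty$. Hence $c$ is simple.

Let $d>0$ be the distance from $c$ to the rest of the spectrum, so that
\begin{equation}\label{gap}
\|(K-c)h\|^2\ge d^2\big(\|h\|^2-(h,\phi)^2\big),\qquad h\in\cH .
\end{equation}
The off-diagonal blocks of $K$ have rank at most one:
\begin{equation}\label{blocks}
\chi K(1-\chi)\phi=pk,\qquad (1-\chi)K\chi\phi=f\,(1-\chi)Kk .
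\end{equation}
Therefore $(K-c)\chi\phi=[K,\chi]\phi=f(1-\chi)Kk-pk$. Taking norms, we find
\begin{equation}\label{key}
d^2\theta(1-\theta)\le Wf^2+p^2\le\min\big(W,\ 4\|K_0\|^2\theta\big).
\end{equation}
It follows that $\theta>0$ everywhere, and that $\theta$ is comparable to $f^2+p^2$ where $\theta\le\frac12$. Choose $\xi_*(t)$ with $\theta(\xi_*(t),t)=\frac12$, and put $y(t)=q(\xi_*(t),t)$. When $c=c_j$ we write $\phi_j$ and $y_j$.

\begin{lemma}\label{tight}
We have $\Omega(r)=o(r)$, and $\Omega(r)=o(r^{1/2})$ if the energy is finite. Moreover,
\begin{equation}\label{loc}
\|1_{\{|q-y(t)|\ge r\}}\phi(t)\|\le\frac{2\Omega(r)}{dr}.
\end{equation}
\end{lemma}

\begin{proof}
Put $f_j(x)=(\phi_j,k_x)$. Then $\delta^2=\sum c_j^2f_j^2$ and $\sum f_j^2\le1$. The map $\varphi\mapsto(\varphi,k_x)$ from $\cH$ to $L^2(dx)$ has norm at most $2$, because $\int(k_x,k_z)\,dz=4$. Hence $\Omega(r)\le2\|K_0\|\sqrt{nr}+|c_{n+1}|r$ for every $n$, and so $\Omega(r)=o(r)$.

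Each of the intervals $(y-r,y)$ and $(y,y+r)$ contains a point where $\delta\le\Omega(r)/r$. By \eqref{key}, $\min(\theta,1-\theta)\le2\delta^2/d^2$ at the corresponding labels. This gives \eqref{loc}.

Finally, split $\phi_j=\phi'+\phi''$, where $\phi'$ is the part on $\{|q-y_j|<r_0\}$. Then $|(\phi',k_x)|\le e^{(r_0-|x-y_j|)/2}$. So the integral of $|f_j|$ over an interval of length $r$ is at most $4e^{r_0/2}+2\|\phi''\|\sqrt r$. As $r_0$ is arbitrary, \eqref{loc} shows that this integral is $o(\sqrt r)$, uniformly in $t$ and in the interval. Consequently $\limsup\Omega(r)/\sqrt r\le2(\sum_{j>n}c_j^2)^{1/2}$ for every $n$. For finite energy, $\sum c_j^2<\infty$ by Proposition \ref{classes}(c).
\end{proof}

To the right of a single peakon, the function
\[
L(\xi,t)=\log\theta(\xi,t)+q(\xi,t)
\]
equals the position of the peak. The next lemma is an approximate form of this fact.

\begin{lemma}\label{L}
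Suppose that $\theta(\xi,t)\le\frac12$, and write $\delta=\delta(q(\xi,t),t)$. Then $|\dot L(\xi,t)-c|\le C\delta^2$. If moreover $\eta\ge\xi$ and $q(\eta,t)\le q(\xi,t)+2$, then $|L(\eta,t)-L(\xi,t)|\le C\delta$.
\end{lemma}

\begin{proof}
Put $h=\chi\phi-(p/c)k$. Then $(K-c)h=f(1-\chi)Kk-(p/c)Kk$, which has norm at most $C\delta\sqrt\theta$. Since $h=\chi h$, we have $(h,\phi)^2\le\frac12\|h\|^2$. So \eqref{gap} gives
\begin{equation}\label{tail}
\|\chi\phi-(p/c)k\|\le C\delta\sqrt\theta .
\end{equation}
Thus the unit vector $\psi=\chi\phi/\sqrt\theta$ has the form $\pm k+h'$ with $\|h'\|\le C\delta$.

By \eqref{g}, $\dot\phi=\frac12(K_--K_+)\phi$. As $K_--K_+$ is skew and $\chi K_+(1-\chi)=0$, we have at every $\xi$
\begin{equation}\label{thetadot}
\dot\theta=(K(1-\chi)\phi,\chi\phi)=\theta\,\big(c-(K\psi,\psi)\big).
\end{equation}
Since $\dot q=(Kk,k)$, we get $\dot L-c=\mp2(Kk,h')-(Kh',h')=O(\delta^2)$.

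For the second assertion, note that
\[
\sqrt{\theta(\eta)/\theta(\xi)}=\|\chi_\eta\psi\|=e^{-(q(\eta)-q(\xi))/2}+O(\delta).
\]
The left side is bounded away from zero. This follows from Gronwall's inequality for \eqref{sys}, since $\theta$ is comparable to $f^2+p^2$ and $\int_\xi^\eta(|\alpha|^2+|\beta|^2)\le C$. We may therefore take logarithms.
\end{proof}

\begin{proposition}\label{speed}
$|y(t)-ct|\le C+C\Omega(|t|)$.
\end{proposition}

\begin{proof}
Summing Lemma \ref{L} over unit steps and using \eqref{slow}, we get
\begin{equation}\label{Ly}
|L(\xi,t)-y(t)|\le C+C\Omega\big(q(\xi,t)-y(t)\big),\qquad \xi\ge\xi_*(t).
\end{equation}
As $\Omega(r)=o(r)$, this implies $\theta(\xi,s)\le Ce^{-(q(\xi,s)-y(s))/2}$ for all $\xi$ and $s$. Take $\xi=\xi_*(t)$ here. Since $|\partial_s\log\theta|\le2\|K_0\|$ by \eqref{thetadot}, and $|\dot q|\le\|K_0\|$, we obtain $y(t)-y(s)\le C(1+|t-s|)$ for all $s$ and $t$. So there is a constant $C_2$ such that, for $T\ge1$ and $R=C_2T$, we have $|y(t)|\le R-3$ whenever $|t|\le T$.

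Fix $\omega_1\in C_c^\infty(1,2)$, nonnegative and with integral one. Put $\omega(x)=R^{-1}\omega_1(x/R)$ and
\[
\ell(t)=\int\omega(q)\,q_\xi L\,d\xi,\qquad |t|\le T .
\]
By \eqref{Ly}, $|\ell(t)-y(t)|\le C+C\Omega(3R)$. Since $\partial_tq_\xi=U_\xi$,
\[
\dot\ell=\int\omega(q)\,q_\xi\dot L\,d\xi+\int(\omega(q)U)_\xi L\,d\xi .
\]
By Lemma \ref{L}, the first integral is $c+O(R^{-1}\int_R^{2R}\delta^2dx)$. In the second, insert a smooth partition of unity $\zeta_n(x)=\zeta(x-n)$, with $\zeta$ supported in $[-1,1]$. In the $n$th term we may subtract a constant from $L$. On the set where $|q-n|\le1$, the oscillation of $L$ is $O(\delta(n,t))$, by Lemma \ref{L}. By \eqref{slow}, $\int|(\zeta_n\omega u)_x|\,dx\le CR^{-1}\delta(n,t)$. Summing over $n$ and using \eqref{slow} again, we conclude that
\begin{equation}\label{elldot}
|\dot\ell-c|\le\frac CR\int_R^{2R}\delta(x,t)^2dx .
\end{equation}
Since $\delta$ is bounded, $|\ell(\pm T)-\ell(0)\mp cT|\le C\Omega(R)$. The subadditivity of $\Omega$ completes the proof.
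\end{proof}

\begin{proof}[Proof of Theorem \ref{res}]
All limits are taken as $t\to\pm\infty$. By Proposition \ref{speed} and Lemma \ref{tight}, $y_j(t)/t\to c_j$. The $c_j$ are distinct, so \eqref{loc} gives $\int|\phi_i||\phi_j|\,d\xi\to0$ for $i\ne j$. Fix $j$, and let $\theta$ and $p$ refer to $\phi_j$. In the expansion
\[
K(1-\chi)\phi_j=c_j(1-\theta)\phi_j+\sum_{i\ne j}c_i\big((1-\chi)\phi_j,\phi_i\big)\phi_i,
\]
the terms with $i>n$ together have norm at most $|c_{n+1}|$. Hence the last sum tends to zero uniformly in $\xi$. Let $\gamma(t)^2$ bound its norm, where $0<\gamma(t)\to0$. Applying $\chi$ and using \eqref{blocks}, we get
\[
\|pk-c_j(1-\theta)\chi\phi_j\|\le\gamma^2 .
\]
For large $|t|$, choose $\xi$ with $1-\theta=\gamma$, and put $x_j(t)=q(\xi,t)$. The distance from $\phi_j$ to the line $\R k_{x_j}$ is then at most $\sqrt\gamma+\gamma/|c_j|$. Therefore
\begin{equation}\label{proj}
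\|\phi_j\otimes\phi_j-k_{x_j}\otimes k_{x_j}\|_2\to0 .
\end{equation}
By \eqref{loc}, this forces $x_j-y_j$ to stay bounded. The assertions about $x_j$ now follow from Proposition \ref{speed} and Lemma \ref{tight}.

The operator $K^{(n)}=K-\sum_{j\le n}c_jk_{x_j}\otimes k_{x_j}$ again has a single-pair kernel. It belongs to the admissible pair
\begin{equation}\label{subtract}
\Big(a-\sum_{j\le n}c_je^{x_j}1_{\{q>x_j\}}b,\ \ b\Big).
\end{equation}
By \eqref{nu}, this pair has the same $\nu$ as $(a,b)$. By \eqref{moments}, its velocity is $(K^{(n)}k_x,k_x)=u^{(n)}(x)$. So it represents $(u^{(n)},\mu^{(n)})$. By \eqref{proj},
\[
\|K^{(n)}\|\to|c_{n+1}|,\qquad \|K^{(n)}\|_2^2\to\sum_{j>n}c_j^2,
\]
the latter in the case of finite energy. Proposition \ref{classes}(a) and \eqref{harnack} now give (a). Proposition \ref{classes}(c) gives $2\sum c_j^2=\mu_0(\R)$ and
\[
\|u^{(n)}(t)\|_{H^1}^2+\nu(t)(\R)\to2\sum_{j>n}c_j^2 .
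\]
As $n$ is arbitrary, $\nu(t)(\R)\to0$, and (b) follows.
\end{proof}

\begin{remark}
Among bounded states, decay is also necessary for such a resolution. The construction \eqref{subtract} works for arbitrary numbers $c_j$ and $x_j$. Suppose that, at suitable times, the solution can be approximated arbitrarily well by finite sums of peakons, in the uniformly local sense of (a). By \eqref{fact} and Proposition \ref{classes}(a), $K_0$ is then a norm limit of operators of finite rank. So the state is decaying, by Proposition \ref{classes}(b).
\end{remark}

When the momentum is a finite measure, the peakons have constant asymptotic phases \cite{ET}. Our last result shows that this fails in the energy space, and that the error $o(|t|^{1/2})$ is optimal.

\begin{proposition}
Let $0\ne u_0\in H^1(\R)$, $\nu_0=0$ and $u_0-u_0''\ge0$. Then, for each $j$ and all large $t$,
\begin{equation}\label{drift}
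x_j(t)\ge c_jt+\frac1{c_j}\int_0^{c_jt/2}u_0\,dx-C .
\end{equation}
If $\epsilon(t)>0$ decreases to zero, then $u_0$ can be chosen so that
\[
\limsup_{t\to\infty}\frac{x_1(t)-c_1t}{\epsilon(t)\sqrt t}=\infty .
\]
\end{proposition}

\begin{proof}
By Remark \ref{rem}(c), $K_0\ge0$. So $c=c_j>0$, and $u\ge0$ at all times. We first sharpen \eqref{Ly}. By \eqref{tail}, there is $\delta_0>0$ such that $p^2$ is comparable to $\theta$ wherever $\theta\le\frac12$ and $\delta\le\delta_0$. At such points \eqref{sys} gives
\[
(\log p^2+q)_\xi=\frac{\alpha\cdot\beta}{c}+\frac{f}{2cp}|\beta|^2=\frac{\alpha\cdot\beta}c+O(|\beta|^2).
\]
We have $\int|\beta|^2d\xi=\mu_0(\R)$ and $\int\delta^2dx\le4\sum c_i^2$. By \eqref{slow}, the set where $\delta>\delta_0$ is covered by a bounded number of unit intervals. Across each of these, $L$ changes by $O(1)$ to the right of $\xi_*$, by Lemma \ref{L}. Since the integrals of $v$ and $u$ over any interval differ by $O(1)$, we obtain
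\[
L(\xi,t)=y(t)+\frac1c\int_{y(t)}^{q(\xi,t)}u(x,t)\,dx+O(1),\qquad \xi\ge\xi_*(t).
\]

Use the notation of the proof of Proposition \ref{speed}, and put $\Phi(x)=\int_x^\infty\omega$. Now \eqref{elldot} gives $\ell(T)-\ell(0)=cT+O(1)$. Hence
\[
y(T)=cT+\frac1c\int_0^\infty\Phi u_0\,dx-\frac1c\int_{y(T)}^\infty\Phi\,u(x,T)\,dx+O(1).
\]
Choose a smooth $\Psi$ with $0\le\Psi\le1$ and $|\Psi'|\le C/T$, vanishing for $x\le cT/2$ and equal to $1$ for $x\ge2cT/3$. For large $T$ we have $y(T)\ge2cT/3$, so the last integral is at most $\int\Psi\Phi\,u(x,T)\,dx$. By \eqref{CH} and \eqref{moments},
\[
\frac d{dt}\int\Psi\Phi u\,dx=\int(\Psi\Phi)'\delta^2dx=O(1/T).
\]
So that integral is at most $\int\Psi\Phi u_0\,dx+O(1)$. Since $\Phi=1$ on $[0,cT/2]$ and $x_j-y_j$ is bounded, \eqref{drift} follows.

By the uniform boundedness principle, there is $m_0\in L^2(0,\infty)$ with
\[
\limsup_{s\to\infty}\frac1{\epsilon(\sqrt s)\sqrt s}\Big|\int_0^sm_0\Big|=\infty .
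\]
We may replace $m_0$ by $|m_0|$. Then $u_0=\frac12e^{-|x|}*m_0$ lies in $H^1(\R)$, and $\int_0^su_0\ge\frac14\int_0^sm_0$ for $s\ge1$. Apply \eqref{drift} with $s=c_1t/2$, noting that $\epsilon(t)\le\epsilon(\sqrt s)$ for large $t$.
\end{proof}

\section*{Appendix}

The following proof uses only Section 2 and the definitions at the start of Section 3.

\begin{propA}
Let $(u,\mu)$ be a conservative solution on $J$, and let $(a_0,b_0)$ represent its initial state. Then the solution has a lift starting from $(a_0,b_0)$.
\end{propA}

\begin{proof}
Note that $P$ is jointly continuous. Let $j_\tau(x)=\tau^{-1}j(x/\tau)$, where $j\ge0$ is smooth, is supported in $(-1,1)$ and has integral one.

\emph{Step 1: the velocity along a characteristic.} Let $\dot\gamma=u(\gamma,t)$. The function $u^\tau=u*j_\tau$ is $C^1$, and $u^\tau_t+uu^\tau_x=-P_x*j_\tau+E_\tau$, where
\[
|E_\tau(x,t)|=\Big|\int j_\tau(x-y)\big(u(x)-u(y)\big)u_y\,dy\Big|\le2\|j\|_\infty\int_{x-\tau}^{x+\tau}u_y^2\,dy .
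\]
This tends to zero at every point, and is locally bounded. Integrate along $\gamma$, taking $j$ supported first in $(0,1)$ and then in $(-1,0)$. It follows that $u(\gamma(t),t)$ is locally Lipschitz, and that its derivative equals both $-P_x(\gamma-,t)$ and $-P_x(\gamma+,t)$ for a.e.\ $t$. The jump of $P_x$ at $x$ is $-\frac12\mu(\{x\})$. So for a.e.\ $t$, the point $\gamma(t)$ is not an atom of $\mu(t)$, and $\frac d{dt}u(\gamma,t)=-P_x(\gamma,t)$.

\emph{Step 2: selection of characteristics.} Put $G=u+u^3-2Pu$. By \eqref{CH}, the measures $dx+\mu(t)$ have distribution functions $F(\cdot,t)$ with $F_t+uF_x=G$. To fix them, require this equation to hold when tested against $j(x)$; one additive constant remains free. Let $X(\cdot,t)$ be the continuous nondecreasing inverse of $F(\cdot,t)$. Both $X$ and $u(X,t)$ are $1$-Lipschitz in the first variable $s$, because $|u_x|\le1+u_x^2$. Hence $G(X(s,t),t)$ is locally Lipschitz in $s$, locally uniformly in $t$.

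The function $F^\tau=F*j_\tau$ is $C^1$ and has $F^\tau_x\ge1$. By the continuity of $u$ and $G$, it satisfies $F^\tau_t+(u+o(1))F_x^\tau=G+o(1)$ locally uniformly. Its inverse $X^\tau$ therefore satisfies $|X^\tau-X|\le\tau$, $0<X^\tau_s\le1$, and
\[
X_t^\tau+G(X,t)X^\tau_s\to u(X,t)\qquad\text{locally uniformly.}
\]
Consequently $X$ is continuous, and $X(s(t),t)$ is a characteristic whenever $\dot s=G(X(s,t),t)$. Since $|u|\le C(1+|x|)$, characteristics stay bounded on compact time intervals, and then so does $s(t)$. The flow $\Gamma_t$ of this equation thus exists on $J$ and consists of increasing, locally bi-Lipschitz homeomorphisms of $\R$.

Put $U_0=u_0(q_0)$ and $s_0(\xi)=q_0(\xi)+U_0(\xi)^2+\int_0^\xi|\beta_0|^2$. Then
\[
s_0'=(1+U_0^2)|\alpha_0|^2+|\beta_0-U_0\alpha_0|^2\ge0,\qquad (q_0)_\#(s_0'\,d\xi)=dx+\mu_0 .
\]
So the free constant in $F$ can be chosen to make $X(s_0(\xi),0)=q_0(\xi)$. Define
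\[
s=\Gamma_t(s_0(\xi)),\qquad q=X(s,t),\qquad U=u(q,t),\qquad Z=s-q-U^2 .
\]
These are locally Lipschitz functions of $s_0(\xi)$, locally uniformly in $t$. Put $r_0=q_\xi$, $r_1=Uq_\xi-U_\xi$ and $r_2=Z_\xi$. Since $q_\#(s_\xi\,d\xi)=dx+\mu(t)$, we have
\begin{equation}
q_\#(r_0\,d\xi)=dx,\qquad q_\#(r_1\,d\xi)=v\,dx,\qquad q_\#(r_2\,d\xi)=\sigma. \tag{A1}
\end{equation}

\emph{Step 3: a linear system.} Let $W=\frac14\int_{-\infty}^\xi e^{q(\eta)-q(\xi)}r_2\,d\eta$. The integral converges, because $|r_2|\le C(1+|q|)s_\xi$. It equals $w(q)$ unless $q$ is an atom of $\mu(t)$. By Step 1 and \eqref{Pw}, for every $\xi$ and a.e.\ $t$,
\[
\dot q=U,\qquad \dot U=-P_x(q)=2W+\tfrac12U^2-P(q),\qquad \dot Z=-4UW .
\]
The functions $U$, $W$ and $P(q)$ are locally absolutely continuous in $\xi$, with derivatives locally dominated by a multiple of $s_0'$. So we may differentiate the integrated equations in $\xi$. Using $W_\xi=\frac14r_2-Wr_0$ and $(P(q))_\xi=-\dot Ur_0$, we get
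\[
\dot r_0=Ur_0-r_1,\qquad \dot r_1=2Wr_0-\tfrac12r_2,\qquad \dot r_2=4Wr_1-Ur_2 .
\]
Now let $\alpha$ and $\beta$ solve
\[
\dot\alpha=\tfrac12(U\alpha-\beta),\qquad \dot\beta=2W\alpha-\tfrac12U\beta
\]
with initial values $\alpha_0$ and $\beta_0$. The triple $(|\alpha|^2,\alpha\cdot\beta,|\beta|^2)$ satisfies the same linear system as $(r_0,r_1,r_2)$, with the same initial values. Hence the two triples coincide.

Put $a=\frac12e^{q/2}\beta$ and $b=e^{-q/2}\alpha$. Then $B=e^{-q}$ and $A=e^qW$. By (A1), the pair is admissible and represents $(u(t),\mu(t))$. Finally, $\dot a=We^{q/2}\alpha=Ab$ and $\dot b=-\frac12e^{-q/2}\beta=-Ba$.
\end{proof}

\begin{thebibliography}{GHR2}

\bibitem[BSS]{BSS} R. Beals, D. Sattinger and J. Szmigielski, \emph{Multipeakons and the classical moment problem}, Adv. Math. 154 (2000), 229--257.

\bibitem[BCZ]{BCZ} A. Bressan, G. Chen and Q. Zhang, \emph{Uniqueness of conservative solutions to the Camassa--Holm equation via characteristics}, Discrete Contin. Dyn. Syst. 35 (2015), 25--42.

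\bibitem[BC]{BC} A. Bressan and A. Constantin, \emph{Global conservative solutions of the Camassa--Holm equation}, Arch. Ration. Mech. Anal. 183 (2007), 215--239.

\bibitem[C]{C} R. Camassa, \emph{Characteristics and the initial value problem of a completely integrable shallow water equation}, Discrete Contin. Dyn. Syst. Ser. B 3 (2003), 115--139.

\bibitem[CH]{CH} R. Camassa and D. Holm, \emph{An integrable shallow water equation with peaked solitons}, Phys. Rev. Lett. 71 (1993), 1661--1664.

\bibitem[E]{E} J. Eckhardt, \emph{The inverse spectral transform for the conservative Camassa--Holm flow with decaying initial data}, Arch. Ration. Mech. Anal. 224 (2017), 21--52.

\bibitem[EK]{EK} J. Eckhardt and A. Kostenko, \emph{The conservative Camassa--Holm flow with step-like irregular initial data}, Proc. Lond. Math. Soc. 130 (2025), e70050.

\bibitem[ET]{ET} J. Eckhardt and G. Teschl, \emph{On the isospectral problem of the dispersionless Camassa--Holm equation}, Adv. Math. 235 (2013), 469--495.

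\bibitem[GHR1]{GHR1} K. Grunert, H. Holden and X. Raynaud, \emph{Global solutions for the two-component Camassa--Holm system}, arXiv:1111.3188.

\bibitem[GHR2]{GHR2} K. Grunert, H. Holden and X. Raynaud, \emph{Periodic conservative solutions for the two-component Camassa--Holm system}, arXiv:1301.1558.

\bibitem[HR]{HR} H. Holden and X. Raynaud, \emph{Global conservative solutions of the Camassa--Holm equation---a Lagrangian point of view}, Comm. Partial Differential Equations 32 (2007), 1511--1549.

\bibitem[KXZ]{KXZ} S. Kotani, J. Xu and S. Zhang, \emph{Toda flow with unbounded initial data}, arXiv:2604.05434.

\bibitem[Le]{Le} J. M. Lee, \emph{Global Lagrangian solutions of the Camassa--Holm equation}, arXiv:1710.05484.

\bibitem[L1]{L1} L.-C. Li, \emph{Factorization problem on the Hilbert--Schmidt group and the Camassa--Holm equation}, Comm. Pure Appl. Math. 61 (2008), 186--209; arXiv:math/0601156.

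\bibitem[L2]{L2} L.-C. Li, \emph{Long time behaviour for a class of low-regularity solutions of the Camassa--Holm equation}, Comm. Math. Phys. 285 (2009), 265--291.

\bibitem[M]{M} H. P. McKean, \emph{Fredholm determinants and the Camassa--Holm hierarchy}, Comm. Pure Appl. Math. 56 (2003), 638--680.

\bibitem[Mo]{Mo} L. Molinet, \emph{A Liouville property with application to asymptotic stability for the Camassa--Holm equation}, Arch. Ration. Mech. Anal. 230 (2018), 185--230.

\bibitem[RW]{RW} R. Romanov and H. Woracek, \emph{Canonical systems with discrete spectrum}, J. Funct. Anal. 278 (2020), 108318.

\end{thebibliography}

\end{document}
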